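\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\g}{\lie{g}}
\newcommand{\z}{\lie{z}}
\newcommand{\GIT}{/\!/}
\newcommand{\Mhat}{\widehat{M}}
\newcommand{\Ztil}{\widetilde{Z}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
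\DeclareMathOperator{\Lie}{Lie}

\title[Lifting along moment maps]{Lifting along moment maps and the Moore--Tachikawa varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a smooth symplectic variety, not necessarily affine, with a multiplicity free Hamiltonian action of a complex reductive group. Using a double fibration by moment maps, we prove that its regular function ring is finitely generated and that the spectrum of this ring has symplectic singularities. As an application, the Moore--Tachikawa varieties of every semisimple group are of finite type, and in genus zero they have symplectic singularities. We also treat parabolic implosions and cotangent bundles of spherical varieties.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $G$ be a connected complex reductive group, and let $(M,\omega)$ be a smooth irreducible symplectic variety on which $G$ acts with an equivariant moment map $\varphi:M\to\g^*\simeq\g$. Our standing assumption is that the action is \emph{multiplicity free}, which means that the general $G$-orbit is coisotropic (cf.\ \cite{GS,Vi}). The variety $M$ need not be affine, so it is not clear that its ring of regular functions is finitely generated. Table \ref{table} lists the examples we have in mind. They are explained in \S\ref{sec:appl}.

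\begin{table}[htbp]
\caption{Three families of multiplicity free varieties}\label{table}
$\begin{array}{l@{\qquad}l@{\qquad}l}
M & \text{group} & \Spec\C[M]\\ \hline
(G^b\times S)/J_b & G^b & \text{Moore--Tachikawa variety } W_b\\[3pt]
T^*(G/U_P) & G\times L & \text{parabolic implosion}\\[3pt]
T^*X,\ X \text{ spherical} & G & \Spec\bigoplus_k H^0(X,S^kT_X)
\end{array}$
\end{table}

\noindent\textbf{Notation.}
All varieties are over $\C$. We write $\C[X]$ for the ring of regular functions on $X$, $\C(X)$ for its function field, and $X\GIT G$ for an affine quotient. A \emph{divisorial valuation} $v$ of $\C(X)$ is the order of vanishing along a prime divisor of a smooth birational model, and $\ord_v\nu$ is the order of a top degree form $\nu$ along that divisor. A normal variety has \emph{symplectic singularities} \cite{Be} if its smooth locus carries a symplectic form that is regular on a resolution.

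\medskip
Our main result is the following.

\begin{introtheorem}[Theorem \ref{thm:main}]
If the action of $G$ on $M$ is multiplicity free, then $\C[M]$ is finitely generated. The morphism $M\to\Spec\C[M]$ is birational, and $\Spec\C[M]$ has symplectic singularities.
\end{introtheorem}

The motivation comes from a conjecture of Moore and Tachikawa \cite{MT}. For a semisimple group $G$, they predicted a two-dimensional topological field theory with values in holomorphic symplectic varieties. A sphere with $b$ holes should give an affine variety $W_b$ with a Hamiltonian action of $G^b$, and gluing of surfaces should correspond to Hamiltonian reduction. Ginzburg and Kazhdan \cite{GK} defined $W_b$ as the spectrum of an explicit ring of invariants for a non-reductive group scheme. The gluing rules have been established at the level of affine schemes \cite{GK,BFN,Ar,CM}. What remained was the finite generation of these rings. In type $A$, Braverman, Finkelberg and Nakajima \cite{BFN} obtained it by identifying $W_b$ with a Coulomb branch, and symplectic singularities then follow from \cite{We,Bel}. To our knowledge, both statements were open for general $G$.

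\begin{introtheorem}[Theorem \ref{thm:MT}]
For every connected semisimple group $G$ and every $b\geq1$, the scheme $W_b$ is of finite type and has symplectic singularities. In particular it has finitely many symplectic leaves.
\end{introtheorem}

Theorem A also applies to $T^*(G/U_P)$, where $U_P$ is the unipotent radical of a parabolic subgroup. For a Borel subgroup, finite generation is due to Ginzburg and Riche \cite{GR}, and symplectic singularities to Gannon \cite{Ga}. Fu and Liu \cite{FL} extended this to quasi-affine horospherical spaces by a geometric method. The spaces $T^*(G/U_P)$ for other parabolic subgroups were studied in \cite{BDGHZ}, and Gannon and Webster \cite{GW} proved finite generation for $GL_n$ and $SL_n$. Corollary \ref{cor:spherical} covers all $G$ and all $P$.

Our method bears some resemblance to the theta lifting of nilpotent orbits of Nishiyama, Ochiai and Zhu \cite{NOZ}. They consider a space with two commuting group actions and two moment maps. Each fiber of one moment map is the closure of a single orbit, and all these fibers are controlled at once because they form a flat family containing the null cone. A variety is then lifted from one side to the other by taking its inverse image and passing to the affine quotient.

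Similar structures appear here twice. First, a generically finite cover of $M$ carries such a double fibration, with a torus as the partner of $G$. The lifts of points are adjoint orbits, and we complete them to a smooth family that includes their degenerations. A regular volume form on this family lifts to the Liouville form of $M$, up to logarithmic factors. This bounds the poles of the Liouville form, and the bound allows us to apply the finite generation of log canonical rings \cite{BCHM}. Second, gluing of surfaces is itself a lifting, and it preserves symplectic singularities in the following sense.

\begin{introtheorem}[Theorem \ref{thm:lift}]
Let $X$ be an affine variety with symplectic singularities and with a Hamiltonian action of a connected reductive group. Then the normalization of each irreducible component of the Hamiltonian reduction of $X$ has symplectic singularities.
\end{introtheorem}

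This applies to surfaces of positive genus (Corollary \ref{cor:genus}). We do not prove that the schemes attached to those surfaces are reduced or normal. For the cotangent bundle of a $3$-large representation, the reduction itself has symplectic singularities by a theorem of Herbig, Schwarz and Seaton \cite{HSS}.

Several ingredients are borrowed. The cross-section of \S\ref{sec:dual} follows Guillemin--Sternberg, Knop and Losev \cite{GS,Kn2,Lo}. Lemma \ref{lem:family} is a version in families of an argument of Panyushev and Hinich \cite{Pa,Hi}. The Appendix gives the construction of the smooth model of $W_b$, which is not new \cite{GK,Bi}.

\section{The dual pair of a multiplicity free variety}\label{sec:dual}

Fix a nondegenerate invariant symmetric form $\langle\,,\rangle$ on $\g$. The moment map is normalized by $\omega(X_M,\cdot)=d\langle\varphi,X\rangle$ for $X\in\g$. For $x\in M$ we then have
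\begin{equation}\label{eq:moment}
\ker d\varphi_x=(\g\cdot x)^{\perp},\qquad
\operatorname{Im}d\varphi_x=\g_x^{\perp},\qquad
\omega_x(X_M,Y_M)=\langle\varphi(x),[X,Y]\rangle .
\end{equation}
The last identity says that the restriction of $\omega$ to an orbit is the pullback of the Kirillov--Kostant form.

Let $Z$ be the closure of $\varphi(M)$. The Lie algebra $\g$ is a finite union of decomposition classes $G\cdot(\z^\circ+e)$ (see \cite{BK}). Here $L$ is a Levi subgroup, $\z$ is the center of $\lie l$, the set $\z^\circ$ consists of those $s\in\z$ with $\g_s=\lie l$, and $e\in[\lie l,\lie l]$ is nilpotent. Choose a smooth, dense, open, $G$-stable subset $Z'\subset Z$ that lies in one such class and over which $\varphi$ is smooth and surjective. Put $M'=\varphi^{-1}(Z')$. By \eqref{eq:moment}, all orbits in $M'$ have dimension $\dim Z$. On $M'$ coisotropy is therefore a closed condition, so every orbit in $M'$ is coisotropic.

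Let $H$ be the identity component of the centralizer of $e$ in $L$. It is the identity component of $G_\xi$ for every $\xi\in\z^\circ+e$. The connected center $C$ of $L$ is central in $H$. Choose an irreducible component $\Sigma$ of $M'\cap\varphi^{-1}(\z^\circ+e)$ such that $G\cdot\Sigma$ is dense in $M$. It is stable under $H$. Let $C_0$ be the kernel of the action of $C$ on $\Sigma$, and put
\[
A=C/C_0,\qquad V=\overline{\varphi(\Sigma)-e}\subset\z,\qquad r=\dim V,\qquad 2m=\dim G/H .
\]

\begin{lemma}\label{lem:fiber}
\begin{enumerate}
\item $V$ is an affine subspace of $\z$ with direction $\z\cap\lie c_0^\perp$, and $\dim A=r$.
\item We have $\dim M=2m+2r$ and $\dim\Sigma=2r$. For general $s\in V$, the fiber $\varphi^{-1}(s+e)$ is a finite disjoint union of $C$-orbits of dimension $r$.
\item The fiber $M_\eta$ of $\varphi$ over the generic point $\eta$ of $Z$ is affine.
\end{enumerate}
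\end{lemma}

\begin{proof}
Let $s\in V$ be general and put $\xi=s+e$. The map $G\times V\to Z$, $(g,s)\mapsto\Ad(g)(s+e)$, is dominant, so $T_\xi Z=[\g,\xi]+T_sV$. This sum is direct, because $[\g,\xi]=\g_\xi^\perp$ and the form is nondegenerate on $\z\subset\g_\xi$. By \eqref{eq:moment}, every $x\in\varphi^{-1}(\xi)$ satisfies
\begin{equation}\label{eq:stab}
\g_x=(T_\xi Z)^\perp=\g_\xi\cap(T_sV)^\perp,\qquad \z\cap\g_x=\z\cap(T_sV)^\perp .
\end{equation}
The general stabilizer of a torus acting on an irreducible variety is the kernel of the action. Taking $x$ general in $\Sigma$, we get $T_sV=\z\cap\lie c_0^\perp$. This space does not depend on $s$, and (1) follows.

Since $\g\cdot x$ is coisotropic, $\ker d\varphi_x$ lies in $\g\cdot x$. Hence $\ker d\varphi_x=\g_\xi\cdot x$, which has dimension $r$ by \eqref{eq:stab}. So $\varphi^{-1}(\xi)$ is smooth of pure dimension $r$, and $\dim M=\dim Z+r=2m+2r$. Again by \eqref{eq:stab}, each $C$-orbit in $\varphi^{-1}(\xi)$ has dimension $r$ and is therefore open in it. The general fiber of $\Sigma\to V$ is a union of such orbits, so $\dim\Sigma=2r$. This proves (2).

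The same linear algebra applies when $s$ is the generic point of $V$, viewed as a point over an algebraic closure of $\C(V)$. The fiber over $s+e$ is then a finite disjoint union of torus orbits, so it is affine. Translating by the generic point of $G$, we see that $M_\eta$ becomes affine after an extension of $\C(Z)$. Affineness descends along field extensions, which gives (3).
\end{proof}

From now on we replace $\Sigma$ by its smooth locus. Put
\[
\Mhat=G\times_H\Sigma\simeq\{(gH,y)\in G/H\times M\mid g^{-1}y\in\Sigma\}.
\]
The map $\Mhat\to M$ is dominant, and it is generically finite by Lemma \ref{lem:fiber} (2). Let $\widehat\omega$ and $\widehat\varphi$ be the pullbacks of $\omega$ and $\varphi$. The torus $A$ acts faithfully on $\Mhat$ by $a[g,x]=[g,ax]$, and this action commutes with $G$. With $\psi[g,x]=\varphi(x)-e$ we obtain the double fibration
\[
\g\xleftarrow{\quad\widehat\varphi\quad}\Mhat\xrightarrow{\quad\psi\quad}V .
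\]

\begin{proposition}\label{prop:dual}
For $\zeta\in\z$, the vector field $\widehat\zeta$ of the $A$-action satisfies $\widehat\omega(\widehat\zeta,\cdot)=d\langle\psi,\zeta\rangle$. For general $s\in V$, the fiber $\psi^{-1}(s)$ is a finite union of $G$-orbits, and its image under $\widehat\varphi$ is the single orbit $G\cdot(s+e)$.
\end{proposition}

\begin{proof}
By $G$-invariance it suffices to check the first assertion at a point $[1,x]$. There $\widehat\zeta$ maps to $\zeta_M(x)$. Put $\xi=\varphi(x)$. For $X\in\g$ and $u\in T_x\Sigma$ we have
\[
\omega(\zeta_M,X_M+u)=\langle[X,\xi]+d\varphi(u),\zeta\rangle=\langle d\varphi(u),\zeta\rangle ,
\]
because $[\xi,\zeta]=0$. The second assertion follows from Lemma \ref{lem:fiber} (2) and $C\subset H$.
\end{proof}

\section{Lifting of volume forms and finite generation}\label{sec:volume}

Put $n=m+r$ and $\nu=\omega^n$. We shall bound the poles of $\nu$ on birational models of $M$. The first step is to place the orbits $G\cdot(s+e)$ in a smooth family over the whole of $V$.

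Complete $e$ to an $\lie{sl}_2$-triple in $\lie l$, and let $\lie l=\bigoplus_i\lie l_i$ be the resulting grading (trivial if $e=0$). Let $\lie l\oplus\lie u$ be a parabolic subalgebra with Levi factor $\lie l$. Put
\[
\lie q=\lie l_{\geq0}\oplus\lie u,\qquad \lie n=\lie l_{\geq2}\oplus\lie u .
\]
Then $\lie q$ is the Lie algebra of a parabolic subgroup $Q$ containing $H$. The space $\lie n$ is an ideal of $\lie q$ with $\langle\lie n,\lie q\rangle=0$, and $s+\lie n$ is $Q$-stable for each $s\in\z$. If $s\in\z^\circ$, then $\ad(s+e)$ is invertible on $\lie u$ and maps $\lie l_{\geq0}$ onto $\lie l_{\geq2}$. Thus
\begin{equation}\label{eq:dense}
[\lie q,s+e]=\lie n\qquad(s\in\z^\circ).
\end{equation}
Consider
\[
\Ztil=G\times_Q(V+\lie n).
\]
The projection $\Ztil\to V$ is smooth, and the map $\Ztil\to\g$, $[g,y]\mapsto\Ad(g)y$, is proper. By \eqref{eq:dense}, the variety $\Ztil$ has dimension $2m+r$, and the $A$-invariant morphism
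\[
p:\Mhat\to\Ztil,\qquad [g,x]\mapsto[g,\varphi(x)],
\]
is dominant. Both $\widehat\varphi$ and $\psi$ factor through $p$.

\begin{lemma}\label{lem:family}
There is a regular relative $2$-form $\kappa$ on $\Ztil$ over $V$ which, on a dense open set, is fiberwise the pullback of the Kirillov--Kostant form.
\end{lemma}

\begin{proof}
Define a left invariant relative $2$-form $\beta$ on $G\times(V+\lie n)$ by giving its value at $(1,y)$:
\[
\beta\bigl((X,u),(X',u')\bigr)=\langle y,[X,X']\rangle+\langle u',X\rangle-\langle u,X'\rangle
\qquad(X,X'\in\g,\ u,u'\in\lie n).
\]
It is regular. By \eqref{eq:dense}, the set of $y$ with $[\lie q,y]=\lie n$ is open and dense. For such $y$, write $u=[Y,y]$ and $u'=[Y',y]$ with $Y,Y'\in\lie q$. The differential of $(g,y)\mapsto\Ad(g)y$ sends $(X,u)$ to $[X+Y,y]$. Since $\langle y,[Y,Y']\rangle=-\langle u,Y'\rangle=0$, we find
\[
\langle y,[X+Y,X'+Y']\rangle=\beta\bigl((X,u),(X',u')\bigr).
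\]
So on a dense open set $\beta$ is the pullback of the Kirillov--Kostant form. It is therefore $Q$-invariant and horizontal everywhere, and it descends to $\Ztil$.
\end{proof}

Choose $\zeta_1,\dots,\zeta_r\in\z$ whose images in $\Lie A$ form a basis of the cocharacter lattice. By Lemma \ref{lem:fiber} (1), the functions $t_i=\langle\,\cdot\,,\zeta_i\rangle$ are affine coordinates on $V$. Hence
\[
\nu_0=\kappa^m\wedge dt_1\wedge\dots\wedge dt_r
\]
is a regular top degree form on $\Ztil$. Since $A$ acts faithfully on $\Mhat$, every character of $A$ is the weight of a nonzero rational function. We can thus choose $f_1,\dots,f_r\in\C(\Mhat)^\times$ with $\widehat\zeta_jf_i=\delta_{ij}f_i$.

\begin{proposition}\label{prop:volume}
For some constant $c\neq0$, we have
\[
\widehat\omega^{\,n}=c\;p^*\nu_0\wedge\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_r}{f_r}.
\]
\end{proposition}

\begin{proof}
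Both sides have top degree, and the fields $\widehat\zeta_i$ are independent at a general point. It is enough to compare the contractions of the two sides with $\widehat\zeta_1,\dots,\widehat\zeta_r$. Since $p$ is $A$-invariant, the right side gives $\pm c\,p^*\nu_0$. By Proposition \ref{prop:dual} and the relations $\widehat\zeta_it_j=0$, the left side gives
\[
\pm\frac{n!}{m!}\;\widehat\omega^{\,m}\wedge dt_1\wedge\dots\wedge dt_r .
\]
This form depends only on the restriction of $\widehat\omega$ to the general fibers of $\psi$. Those fibers are finite unions of $G$-orbits. On them $\widehat\omega$ agrees with $p^*\kappa$, by \eqref{eq:moment} and Lemma \ref{lem:family}.
\end{proof}

\begin{corollary}\label{cor:pole}
Let $v$ be a divisorial valuation of $\C(M)$ that is nonnegative on $\C[Z]$ and nontrivial on $\C(Z)$. Then $\ord_v\nu\geq0$.
\end{corollary}

\begin{proof}
Let $w$ be a divisorial valuation of the finite extension $\C(\Mhat)$ lying over $v$, with ramification index $k$. Since $\Ztil\to\g$ is proper, $w$ has a center on $\Ztil$. This center is not all of $\Ztil$, because $w$ is nontrivial on $\C(Z)$. Choose \'etale coordinates $y_1,\dots,y_d$ on $\Ztil$ at a general point of the center, with $y_1$ vanishing on the center. Then
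\[
\nu_0=h\,y_1\;\frac{dy_1}{y_1}\wedge dy_2\wedge\dots\wedge dy_d ,
\]
where $w(h)\geq0$, $w(y_1)\geq1$ and $w(y_i)\geq0$ for all $i$.

Let $E$ be the divisor of $w$ on a smooth model. At the generic point of $E$, the forms $dy_i$, $dy_1/y_1$ and $df_j/f_j$ are sections of $\Omega^1(\log E)$. A top degree product of such sections has at most a simple pole. Proposition \ref{prop:volume} now gives $\ord_w\widehat\omega^{\,n}\geq w(y_1)-1\geq0$. The claim follows from the Hurwitz formula $\ord_w\widehat\omega^{\,n}+1=k(\ord_v\nu+1)$.
\end{proof}

To turn this estimate into finite generation, we use three known results.
\begin{enumerate}
\item[(a)] \cite[Th.~1.2]{BCHM} Let $N\to Y$ be a projective morphism of normal quasi-projective varieties, and let $(N,\Delta)$ be a klt pair with $\Delta$ rational. If $K_N+\Delta$ is big over $Y$, then the relative log canonical algebra is finitely generated over $\mathcal O_Y$.
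\item[(b)] \cite{El} Canonical singularities are rational.
\item[(c)] \cite[Th.~6]{Na} A normal variety with a symplectic form on its smooth locus has symplectic singularities if and only if it has rational Gorenstein singularities.
\end{enumerate}

\begin{lemma}\label{lem:criterion}
Let $M$ be any smooth irreducible variety with a nowhere vanishing top degree form $\nu$. Let $B\subset\C[M]$ be a finitely generated subalgebra with fraction field $\C(M)$. Suppose that $\ord_v\nu\geq0$ for every divisorial valuation $v$ that is nonnegative on $B$. Then:
\begin{enumerate}
\item $\C[M]$ is finitely generated.
\item The morphism $\pi:M\to X=\Spec\C[M]$ is an isomorphism over an open set whose complement has codimension at least $2$.
\item $X$ has rational Gorenstein singularities.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Chow's lemma, $M$ contains a quasi-projective open set whose complement has codimension at least $2$. So we may assume here that $M$ is quasi-projective. The normalization of $B$ lies in $\C[M]$, so we may also assume that $Y=\Spec B$ is normal. By Hironaka's theorem, $M$ is a dense open subset of a smooth variety $N$, projective over $Y$, such that $D=N\setminus M$ is a simple normal crossing divisor.

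By hypothesis the canonical divisor $K_N=\operatorname{div}\nu$ is effective. It is supported on $D$. Hence $\Gamma=2K_N+D$ is effective with support exactly $D$. The pair $(N,\frac12D)$ is klt, and every divisor on $N$ is big over $Y$ because $N\to Y$ is birational. By (a), the ring $\bigoplus_{k\geq0}H^0(N,k\Gamma)$ is finitely generated. It maps onto
\[
\bigcup_{k\geq0}H^0(N,k\Gamma)=\C[N\setminus D]=\C[M].
\]

(2) The variety $X$ is normal and $\pi$ is birational. Let $E\subset X$ be a prime divisor, and suppose that $\pi^{-1}(E)$ does not dominate $E$. Choose $g\in\C[X]$ vanishing on $\pi(\pi^{-1}(E))$ but not on $E$. Since $X$ is affine, there is a rational function $h$ whose only polar divisor is $E$. For large $k$, the function $g^kh$ is regular on $M$, hence on $X$. But it has a pole along $E$, a contradiction.

So some point of $M$ lies over the generic point of $E$. Its local ring dominates the valuation ring of $E$, and must equal it. Thus $\pi$ is an isomorphism over a neighborhood of that generic point.

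(3) By (2), the form $\nu$ trivializes the canonical sheaf of $X$. The discrepancy of a divisorial valuation $v$ centered on $X$ is therefore $\ord_v\nu$, which is nonnegative. So $X$ has canonical singularities. By (b) they are rational, hence Cohen--Macaulay, and hence Gorenstein.
\end{proof}

We can now prove Theorem A.

\begin{theorem}\label{thm:main}
Let $M$ be a smooth irreducible symplectic variety with a multiplicity free Hamiltonian action of a connected reductive group. Then $\C[M]$ is finitely generated, and $X=\Spec\C[M]$ has symplectic singularities. The morphism $M\to X$ identifies the symplectic forms, and it is an isomorphism over an open set whose complement has codimension at least $2$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:fiber} (3) and flat base change,
\[
M_\eta=\Spec\bigl(\C[M]\otimes_{\C[Z]}\C(Z)\bigr).
\]
Choose finitely many elements of $\C[M]$ that generate $\C[M_\eta]$ over $\C(Z)$. Let $B$ be the algebra they generate over $\C[Z]$. Its fraction field is $\C(M)$.

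Let $v$ be a divisorial valuation that is nonnegative on $B$. If $v$ is nontrivial on $\C(Z)$, then $\ord_v\nu\geq0$ by Corollary \ref{cor:pole}. If $v$ is trivial on $\C(Z)$, then it is nonnegative on $\C[M_\eta]$. In that case it has a center on the smooth variety $M$, where $\nu$ is regular, and again $\ord_v\nu\geq0$.

Thus Lemma \ref{lem:criterion} applies. By part (2) of that lemma, $\omega$ extends to the smooth locus of $X$. The extension is nondegenerate, since $\omega^n$ vanishes on no divisor. Part (3) and (c) complete the proof.
\end{proof}

\begin{remark}
The theorem fails without the multiplicity free assumption. Nagata's counterexample to Hilbert's fourteenth problem gives a subgroup $F\subset G$ for which $\C[G/F]$ is not finitely generated. This ring is a quotient of $\C[T^*(G/F)]$.
\end{remark}

\section{Lifting of symplectic singularities}\label{sec:lift}

The following definition extends the construction of \cite{NOZ} to singular Hamiltonian varieties.

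\begin{definition}
Let $X$ be an affine Hamiltonian $G\times G'$-variety with moment maps $\varphi$ and $\psi$. Let $X'$ be an affine Hamiltonian $G'$-variety with moment map $\psi'$. The \emph{lift} of $X'$ through $X$ is the Hamiltonian $G$-scheme
\[
\theta(X')=\{(x,x')\in X\times X'\mid\psi(x)+\psi'(x')=0\}\GIT G' .
\]
\end{definition}

This is the Hamiltonian reduction of $X\times X'$, and it suffices to study reductions. We need a theorem of Kaledin \cite[Th.~2.3]{Ka}: a variety with symplectic singularities has finitely many symplectic leaves, each leaf $\mathcal L$ is locally closed, and the symplectic form of $\mathcal L$ is regular on a resolution of $\overline{\mathcal L}$.

\begin{theorem}\label{thm:lift}
Let $X$ be an affine variety with symplectic singularities. Let a connected reductive group $G'$ act on $X$ with equivariant moment map $\psi$, and give $Y=\psi^{-1}(0)\GIT G'$ the reduced structure. Then $Y$ has finitely many symplectic leaves. The normalization of every irreducible closed Poisson subvariety $Y_0\subset Y$ has symplectic singularities. This holds in particular for the irreducible components of $Y$.
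\end{theorem}

\begin{proof}
We view $Y$ as a closed Poisson subvariety of $X\GIT G'$. Let $I_0\subset\C[X]^{G'}$ be the ideal of $Y_0$, and let $R:\C[X]\to\C[X]^{G'}$ be the Reynolds operator. Put
\[
I=\{f\in\C[X]\mid R(fg)\in I_0\text{ for all }g\in\C[X]\}.
\]
This is the largest $G'$-stable ideal whose invariants lie in $I_0$. Hence it is radical, and its zero set $\Lambda$ is the smallest closed $G'$-stable subset of $X$ that maps onto $Y_0$. By minimality, $\Lambda$ is irreducible and contained in $\psi^{-1}(0)$. Moreover $\Lambda\GIT G'=Y_0$.

The orbits of non-maximal dimension form a proper closed subset of $\Lambda$, which by minimality does not map onto $Y_0$. So the general fiber of $q:\Lambda\to Y_0$ is a single orbit.

For $f\in\C[X]^{G'}$, the derivation $\delta_f=\{f,\cdot\}$ commutes with $R$ and preserves $I_0$. The identity
\[
R(g\,\delta_fh)=\delta_fR(gh)-R(h\,\delta_fg)
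\]
shows that it preserves $I$. Thus $\delta_f$ is tangent to $\Lambda$.

Let $\mathcal L$ be the leaf of $X$ containing the general point $x$ of $\Lambda$, and let $\omega_\Lambda$ be the restriction of the symplectic form of $\mathcal L$ to $\Lambda$. The kernel of $\omega_\Lambda$ at $x$ contains $\g'\cdot x$, because $\psi$ vanishes on $\Lambda$. Conversely, a vector $u$ in this kernel satisfies $df(u)=\pm\omega_\Lambda(\delta_f,u)=0$ for all invariants $f$. So $u\in\ker dq_x=\g'\cdot x$. It follows that $\omega_\Lambda=q^*\omega_0$ for a rational $2$-form $\omega_0$ on $Y_0$. This form is generically nondegenerate and inverse to the Poisson structure. In particular $\dim Y_0$ is even.

Next we show that $\omega_0$ is regular on a resolution $\widetilde Y\to Y_0$. Let $\Lambda'$ be the component of $\Lambda\times_{Y_0}\widetilde Y$ that is birational to $\Lambda$. Quotients by $G'$ commute with base change, so the closed $G'$-stable set $\Lambda'$ has closed image in $\widetilde Y$. Hence $\Lambda'\to\widetilde Y$ is surjective. Take a resolution $\widetilde\Lambda\to\Lambda'$. The rational map from $\widetilde\Lambda$ to a resolution of $\overline{\mathcal L}$ is defined in codimension one, so $\omega_\Lambda$ is regular on $\widetilde\Lambda$ by Kaledin's theorem.

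Let $E\subset\widetilde Y$ be a prime divisor. By surjectivity, some prime divisor of $\widetilde\Lambda$ dominates $E$. Near a general point of that divisor, the map to $\widetilde Y$ is given in analytic coordinates by
\[
(u,x_2,\dots,x_d,x_{d+1},\dots)\longmapsto(u^k,x_2,\dots,x_d).
\]
Under such a map, a form with a pole along $E$ pulls back to a form with a pole. So $\omega_0$ is regular along $E$.

Finally, let $Y_1\subset Y_0$ be the locus where $Y_0$ is singular or its Poisson structure is degenerate. It is a proper closed Poisson subvariety. By what we have proved, its components have even dimension, so it has codimension at least $2$. Therefore $\omega_0$ is a symplectic form on the smooth locus of the normalization of $Y_0$, and this normalization has symplectic singularities. Induction on the dimension, applied to the components of $Y_1$, shows that there are finitely many leaves.
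\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Moore--Tachikawa varieties}

Let $G$ be connected and semisimple, and let $S\subset\g$ be a Kostant slice. The universal centralizer
\[
J=\{(g,s)\in G\times S\mid\Ad(g)s=s\}
\]
is a smooth, affine, commutative group scheme over $S$. For $b\geq1$, let $J_b$ be the kernel of the product map $J\times_S\dots\times_SJ\to J$, with $b$ factors. It acts on $G^b\times S$ by right translations. Following Ginzburg and Kazhdan, we put
\[
W_b=\Spec\C[G^b\times S]^{J_b}.
\]
See \cite[\S5]{BFN} and \cite{Ar} for other descriptions of this scheme.

\begin{theorem}\label{thm:MT}
The ring $\C[G^b\times S]^{J_b}$ is finitely generated. The variety $W_b$ has dimension $b\dim G-(b-2)\rank G$ and has symplectic singularities. In particular it is normal, has rational Gorenstein singularities, and has finitely many symplectic leaves.
\end{theorem}

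\begin{proof}
By Proposition \ref{prop:Mb}, the quotient $M_b=(G^b\times S)/J_b$ is a smooth irreducible symplectic variety of the stated dimension, and the action of $G^b$ on it is multiplicity free. We have $\C[M_b]=\C[G^b\times S]^{J_b}$. Apply Theorem \ref{thm:main}, then (c) and Kaledin's theorem.
\end{proof}

\subsection{General punctures and positive genus}

Let $e_1,\dots,e_b\in\g$ be nilpotent, and let $S_{\mathbf e}\subset\g^b$ be the product of their Slodowy slices. The scheme attached to a sphere with punctures of these types is $W_{\mathbf e}=\varphi^{-1}(S_{\mathbf e})\subset W_b$. It is the lift of $G^b\times S_{\mathbf e}$ through $W_b$.

\begin{corollary}
The scheme $W_{\mathbf e}$ is normal, and each of its connected components has symplectic singularities.
\end{corollary}

\begin{proof}
The action map $G^b\times S_{\mathbf e}\to\g^b$ is smooth, and so is its base change $G^b\times W_{\mathbf e}\to W_b$. Hence $W_{\mathbf e}$ is normal with rational Gorenstein singularities, and its smooth locus is its intersection with the smooth locus of $W_b$. A Slodowy slice meets every adjoint orbit transversally in a symplectic subvariety \cite{GG}. Its inverse image under a moment map on a smooth symplectic variety is therefore symplectic. Now apply (c).
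\end{proof}

A surface of genus $\gamma\geq1$ with $b\geq0$ holes is obtained by gluing $\gamma$ pairs of holes of a sphere. The corresponding scheme $W_{\gamma,b}$ is the Hamiltonian reduction of $W_{2\gamma+b}$ by $G^\gamma$, where each factor acts at one pair of holes. Hilbert's finiteness theorem, together with Theorems \ref{thm:MT} and \ref{thm:lift}, gives the following.

\begin{corollary}\label{cor:genus}
The scheme $W_{\gamma,b}$ is of finite type. Its underlying reduced scheme has finitely many symplectic leaves, and the normalization of each irreducible component has symplectic singularities.
\end{corollary}

\subsection{Cotangent bundles}

Let $G$ again be connected and reductive. A normal $G$-variety is \emph{spherical} if a Borel subgroup has a dense orbit in it.

\begin{corollary}\label{cor:spherical}
\begin{enumerate}
\item For every smooth spherical $G$-variety $X$, the ring $\C[T^*X]=\bigoplus_kH^0(X,S^kT_X)$ is finitely generated, and its spectrum has symplectic singularities.
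\item The same holds for $X=G/U_P$, where $U_P$ is the unipotent radical of any parabolic subgroup $P\subset G$.
\end{enumerate}
\end{corollary}

\begin{proof}
The cotangent bundle of a spherical homogeneous space is multiplicity free \cite{Kn1,Vi}. Applying this to the open orbit of $X$, we obtain (1) from Theorem \ref{thm:main}.

For (2), write $P=LU_P$ and let $G\times L$ act on $G/U_P$ by left and right translations. Let $B\subset P$ be a Borel subgroup of $G$ containing a maximal torus of $L$, and let $B^-$ be the opposite Borel subgroup. The orbit of the base point under $B^-\times(B\cap L)$ is $B^-B/U_P$, which is open. So $G/U_P$ is spherical for $G\times L$, and (1) applies.
\end{proof}

\section{Appendix}

Here we construct the variety $M_b$ used in Theorem \ref{thm:MT}, together with its symplectic form and its moment map. The group $G$ is connected and semisimple, of rank $\ell$.

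Let $p_1,\dots,p_\ell$ be basic invariants of $\g$, and let $\g_\reg$ be the set of regular elements. We use the following results of Kostant \cite{Ko} (see also \cite[\S2.1]{Ng}). The $p_k$ identify $S$ with $\g\GI​T G$. The resulting map $\g_\reg\to S$ is smooth. At a regular element $s$, the gradients $\nabla p_k(s)$ form a basis of $\g_s$. The map
\[
G\times S\to\g_\reg,\qquad(g,s)\mapsto\Ad(g)s,
\]
is a torsor under the pullback of $J$. It is also the moment map for the left action of $G$ on $G\times S$, which is a symplectic subvariety of $T^*G$.

\begin{proposition}\label{prop:Mb}
The quotient $M_b=(G^b\times S)/J_b$ exists as a smooth irreducible variety of dimension $b\dim G-(b-2)\ell$. It carries a symplectic form for which the left action of $G^b$ is Hamiltonian and multiplicity free.
\end{proposition}

\begin{proof}
Put $Z_b=\g_\reg\times_S\dots\times_S\g_\reg$, with $b$ factors. This scheme is smooth, and $G^b\times S\to Z_b$ is a torsor under $J\times_S\dots\times_SJ$. Define $M_b\to Z_b$ to be the $J$-torsor induced by the product map. Since $J$ is smooth and affine over $S$, this torsor is a scheme, smooth and affine over $Z_b$. The map $G^b\times S\to M_b$ is a $J_b$-torsor, so it is smooth and surjective. This gives irreducibility and the dimension formula.

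On $G\times S$, the Hamiltonian vector field of $p_k(s)$ is the infinitesimal right translation by $\nabla p_k(s)$. Inside $(G\times S)^b$, the subvariety $G^b\times S$ is cut out transversally by the functions $p_k(s_i)-p_k(s_{i+1})$. Their Hamiltonian vector fields span the tangent spaces of the $J_b$-orbits. Therefore the symplectic form restricts to a closed $2$-form on $G^b\times S$ whose kernel is exactly the vertical tangent bundle over $M_b$.

Over the semisimple points of $S$, the fibers of $J_b$ are tori and hence connected. So the form descends to a dense open subset of $M_b$. As $G^b\times S\to M_b$ is smooth and surjective, the descended form is regular and nondegenerate on all of $M_b$.

The moment map is the composite $M_b\to Z_b\subset\g^b$, that is,
\[
\varphi[g_1,\dots,g_b,s]=(\Ad(g_1)s,\dots,\Ad(g_b)s).
\]
It is smooth onto $Z_b$. Its fiber through $[g_1,\dots,g_b,s]$ is the image of $g_1G_s\times\dots\times g_bG_s\times\{s\}$, which lies in a single $G^b$-orbit. By \eqref{eq:moment}, every $G^b$-orbit is coisotropic.
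\end{proof}

\end{document}
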